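\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\bC}{\overline{\mathbb C}}
\newcommand{\bR}{\overline{\mathbb R}}
\newcommand{\B}{\mathcal B}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Rational functions with complex conjugate critical points]{Rational functions with complex conjugate critical points and a sharp extension of the Shapiro theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

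\begin{abstract}
Suppose that the Wronskian of a space of polynomials of degree at most $d$ has real coefficients. It is known that the space is real if all zeros of the Wronskian are real. We prove that it is enough for each zero in the upper half-plane to be at hyperbolic distance at least $\operatorname{arcosh}(d-1)$ from the convex hull of the other zeros. This constant is best possible in every Grassmannian other than a projective space. We also give a sharp condition that does not involve the degree, and a converse for one pair of non-real zeros.

In particular, a rational function of degree $d$ whose critical points are symmetric with respect to a circle and separated in this way maps the circle into a circle.
\end{abstract}

\maketitle

\section{Introduction}

We say that two rational functions are \emph{equivalent} if they differ by a M\"obius transformation of the target sphere. Eremenko and Gabrielov \cite{EG} proved that a rational function with only real critical points is equivalent to a real one. If the critical set is merely symmetric with respect to the real line, this can fail already in degree $3$. We determine how far the critical points may leave the real line before it can fail.

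A \emph{configuration} is a finite subset $Z\subset\bC$ with multiplicities. It is \emph{symmetric} if it is invariant under complex conjugation. Give the upper half-plane $\Hp$ the hyperbolic metric of curvature $-1$, with ideal boundary $\bR=\R\cup\{\infty\}$. For $z\in Z\cap\Hp$, let $\rho(z)$ be the distance from $z$ to the hyperbolic convex hull of the remaining points of $Z$ in $\Hp\cup\bR$. Thus $\rho(z)=0$ if $z$ is a multiple point. We put
$$\rho(Z)=\min_{z\in Z\cap\Hp}\rho(z),$$
so that $\rho(Z)=+\infty$ when all points of $Z$ are real.

\begin{theorem}\label{t1}
Let $f$ be a rational function of degree $d\ge3$ whose critical points form a symmetric configuration $Z$. If
$$\cosh\rho(Z)\ge d-1,$$
then $f$ is equivalent to a real rational function. For no $d$ can $d-1$ be replaced by a smaller number.
\end{theorem}

In elementary terms, the hypothesis asks the following of each critical point $z\in\Hp$: it is simple, and some real M\"obius transformation sends it to $e^{i\alpha}$ with $0<\alpha\le\arcsin(1/(d-1))$, while all critical points other than $z,\bar z$ go to the closed left half-plane. No critical point has to be real. For example, those in $\Hp$ may be the vertices of a large regular $(d-1)$-gon.

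Theorem \ref{t1} is the case $k=2$ of a result about Wronskians. Let $2\le k\le d-1$, let $\Gr$ be the Grassmannian of $k$-dimensional spaces of complex polynomials of degree at most $d$, and let $n=k(d+1-k)$ be its dimension. For $V\in\Gr$, the zeros of the Wronskian of a basis of $V$ form a configuration $Z(V)$ of $n$ points, the missing zeros being placed at $\infty$. The space $V$ is \emph{real} if it has a basis of real polynomials. A symmetric configuration $Z$ of $n$ points will be called \emph{totally real} if every $V\in\Gr$ with $Z(V)=Z$ is real.

For a point $b\in\bC$ and a partition $\lambda$, the Schubert cell $\Omega_\lambda(b)$ consists of those $V$ whose nonzero elements vanish at $b$ to the orders $\lambda_i+k-i$, $1\le i\le k$. For such $V$, the multiplicity of $b$ in $Z(V)$ is $|\lambda|$. So the solutions of $Z(V)=Z$ split into intersections of Schubert cells attached to the points of $Z$. We call these the \emph{Schubert problems on $Z$}. The conjecture of B. and M. Shapiro was settled as follows.

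\begin{thmA}[Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2}]
If $Z\subset\bR$, then $Z$ is totally real, and all Schubert problems on $Z$ are transversal.
\end{thmA}

Our main result extends this to non-real points, with a constant that does not depend on $k$.

\begin{theorem}\label{t2}
Let $Z$ be a symmetric configuration of $n$ points.
\begin{itemize}
\item[(a)] If $\cosh\rho(Z)\ge d-1$, then $Z$ is totally real.
\item[(b)] If $\cosh\rho(Z)>d-1$, then all Schubert problems on $Z$ are transversal.
\item[(c)] For all $k$ and $d$, the number $d-1$ in {\rm(a)} cannot be decreased, and the strict inequality in {\rm(b)} cannot be relaxed.
\end{itemize}
\end{theorem}

In particular, any $2d-2$ distinct points that form a symmetric configuration with $\cosh\rho(Z)>d-1$ are the critical points of exactly $\frac1d\binom{2d-2}{d-1}$ classes of real rational functions of degree $d$. This extends \cite[Theorem 2]{EG}. For one conjugate pair we obtain an exact region.

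\begin{corollary}
Let $F\subset\bR$ be a closed set with at least two points, and let $z\in\Hp$. All configurations $\{z,\bar z,w_1,\dots,w_{n-2}\}$ with $w_j\in F$ are totally real if and only if $\cosh\dist(z,\conv F)\ge d-1$.
\end{corollary}

The next condition is independent of the degree and admits multiple non-real points.

\begin{theorem}\label{t3}
Let $V\in\Gr$ and suppose that $Z(V)$ is symmetric. Assume that at each non-real point $z\in Z(V)$, of multiplicity $m$, the orders of vanishing of the elements of $V$ are $0,1,\dots,k-2,k-1+m$, and that
\begin{equation}\label{sum}
\sum_{w\ne z,\bar z,\infty}\frac1{|z-w|}\le\frac1{(m+1)|\Im z|},
\end{equation}
the sum being over $Z(V)$ with multiplicities. Then $V$ is real. For no $m$ can $m+1$ be replaced by a smaller number.
\end{theorem}

The assumption on the orders is automatic when $m=1$. It is also automatic when $V$ is spanned by the coprime numerator and denominator of a rational function. So a rational function whose critical points are symmetric and satisfy \eqref{sum} is equivalent to a real one.

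In the opposite direction we prove that, for one conjugate pair, separation from the convex hull is necessary in every single instance.

\begin{theorem}\label{t4}
Let $Z=\{z,\bar z,w_1,\dots,w_{n-2}\}$, where $z\in\Hp$ and $w_j\in\bR$. Put $\zeta_j=(w_j-z)/(w_j-\bar z)$, and let $\zeta_*$ be the mean of these numbers. If $Z$ is totally real, then
$$\sum_j|\zeta_j-\zeta_*|^2\le\sqrt{13}-1\qquad\text{and}\qquad\rho(Z)>0.$$
\end{theorem}

For comparison, Theorem \ref{t3} says that $\sum|\zeta_j-1|\le1$ is sufficient. These results stop short of describing the set of all totally real configurations. The constant in Theorem \ref{t4} is not claimed to be optimal, and we have no analogue of that theorem for several pairs.

A survey of the Shapiro conjecture is \cite{So}. Levinson and Purbhoo \cite{LP} gave a topological proof, and Karp and Purbhoo \cite{KP} strengthened the conclusion to total positivity when the zeros lie on a half-line. For non-real zeros, the number of real solutions was explored in \cite{HHS}, and lower bounds that depend on the number of conjugate pairs were obtained by Mukhin and Tarasov \cite{MT} and in \cite{LP}; see \cite{BL} for other fields. That a double real zero can be pushed slightly off the axis without loss of reality follows from transversality (compare \cite{LP}), but this gives no estimate. The closest statement of our type that we know is in \cite{MTV3}: a real \emph{discrete} Wronskian with imaginary step forces reality if its zeros lie in a certain strip. That strip shrinks to the real line as the step tends to zero.

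Here is an outline of the proof. By \cite{MTV2}, the solutions of a Schubert problem are the joint eigenvalues of a commutative algebra of operators. Mukhin and Tarasov \cite{MT} observed that for a symmetric configuration these operators are self-adjoint for an indefinite Hermitian form, and they suggested looking for a better form. We multiply their form by one involution for each conjugate pair. The involution is the sign of a suitable Gaudin Hamiltonian. If these signs remain defined while the pairs are moved to the real axis, the new form is positive definite (Section 2). This kind of argument is familiar from Krein's stability theory \cite{GLR}. The main point is to keep the spectrum of the Hamiltonian off the imaginary axis in the whole range of Theorem \ref{t2}. This is done in Section 3, by an inequality for sums of transpositions that is proved with random signs. Section 4 constructs the motion and proves Theorem \ref{t2}(a),(b). Theorems \ref{t3} and \ref{t4} are treated in Sections 5 and 6. Section 7 contains the examples that show sharpness, and the proofs of the Corollary and of Theorem \ref{t1}.

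The group $SL_2(\R)$ acts on polynomials of degree at most $d$ by change of variable. This action preserves reality, transversality and $\rho$, and we use it freely. Hermitian products are linear in the first argument, and $(i\,j)$ denotes a transposition. Throughout,
$$\mu=d-1,\qquad \nu=\sqrt{\mu^2-1},\qquad\theta=\arcsin(1/\mu),\qquad c=d+1-2k.$$

\section{The Bethe algebra and its Hermitian forms}

Fix distinct complex numbers $b_1,\dots,b_r$ and partitions $\lambda,\lambda^1,\dots,\lambda^r$ with at most $k$ parts, such that the numbers $m_s=|\lambda^s|$ add up to $N=|\lambda|$. Let $\Omega$ be the scheme-theoretic intersection of the cells $\Omega_{\lambda^s}(b_s)$ with the cell of spaces whose elements have degrees $\lambda_i+k-i$. Every Schubert problem on a configuration $Z$ has this form, the $b_s$ being the finite points of $Z$. If $\infty\notin Z$, then $N=n$ and $\lambda$ is the rectangle with $k$ rows and $d+1-k$ columns.

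Divide $\{1,\dots,N\}$ into blocks $I_s$ of sizes $m_s$, and put $z_j=b_s$ for $j\in I_s$. Give $(\C^k)^{\otimes N}$ its standard Hermitian product. The $\mathfrak{gl}_k$-highest weight vectors of weight $\lambda$ form the irreducible unitary representation $S^\lambda$ of the symmetric group $S_N$. Choose in each $(\C^k)^{\otimes I_s}$ a copy of the irreducible $\mathfrak{gl}_k$-module $L_{\lambda^s}$, and put
$$M=S^\lambda\cap(L_{\lambda^1}\otimes\dots\otimes L_{\lambda^r}).$$
As the $\lambda^s$ and their copies vary, $S^\lambda$ is a direct sum of subspaces of this kind. With $e^{(j)}_{pq}$ denoting a matrix unit acting on the $j$th factor, define operators $B_i(u)$ by the row determinant
$$\operatorname{rdet}\Big(\delta_{pq}\partial_u-\sum_{j=1}^N\frac{e^{(j)}_{qp}}{u-z_j}\Big)_{p,q=1}^k=\partial_u^k+\sum_{i=1}^kB_i(u)\,\partial_u^{k-i}.$$
In particular,
\begin{equation}\label{B2}
B_2(u)=\sum_{i<j}\frac{1-(i\,j)}{(u-z_i)(u-z_j)}.
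\end{equation}

\begin{thmB}[{\cite[\S5]{MTV2}, \cite[\S5]{MT}}]
The operators $B_i(u)$ preserve $M$ and generate on it a commutative unital algebra $\B$. There is an isomorphism $\B\cong\C[\Omega]$ under which $B_i(u)$ becomes the function whose value at $V$ is the coefficient of $\partial_u^{k-i}$ in the monic differential operator with kernel $V$. As a $\B$-module, $M$ is isomorphic to $\B$. The adjoint of $B_i(u)$ is obtained by conjugating $u$ and all the $b_s$.
\end{thmB}

We write $X(V)$ for the value of $X\in\B$ at $V\in\Omega$. These values are the eigenvalues of $X$ on $M$. The residues of \eqref{B2} show that $\B$ contains the Gaudin Hamiltonians
$$H_s=\sum_{q\ne s}\frac{T_{sq}}{b_s-b_q},\qquad T_{sq}=\sum_{i\in I_s,\ j\in I_q}(i\,j).$$

From now on the data are symmetric: there is an involution $s\mapsto s'$ with $b_{s'}=\bar b_s$ and $\lambda^{s'}=\lambda^s$. We take the same copy of $L_{\lambda^s}$ for $s$ and $s'$. For $s\ne s'$, let $P_s$ exchange the blocks $I_s$ and $I_{s'}$. Let $J$ be the product of the $P_s$ over all conjugate pairs, and put $X^\#=JX^*J$. Theorem B gives $B_i(u)^\#=B_i(\bar u)$. So $\#$ is an antilinear involution of $\B$, and it fixes the generators $B_i(u)$ with real $u$.

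\begin{lemma}\label{l1}
{\rm(a)} A point $V\in\Omega$ is real if and only if $B_i(u)(V)$ is real for all $i$ and all real $u\ne b_1,\dots,b_r$. In this case $X^\#(V)=\overline{X(V)}$ for all $X\in\B$.

{\rm(b)} For fixed partitions and a fixed involution, the property that all points of $\Omega$ are real is closed in the set of symmetric tuples of distinct points $b_s$.
\end{lemma}

\begin{proof}
A space is real if and only if its monic differential operator is real. In that case the antilinear homomorphisms $X\mapsto X^\#(V)$ and $X\mapsto\overline{X(V)}$ agree on generators. For (b), the $B_i(u)$ act on the fixed space $M$ and depend continuously on the $b_s$, so their spectra remain real in a limit.
\end{proof}

For $s\ne s'$ put
\begin{equation}\label{R}
R_s=(b_s-b_{s'})H_s=T_{ss'}+\sum_{q\ne s,s'}\frac{b_s-b_{s'}}{b_s-b_q}\,T_{sq}.
\end{equation}
Then $R_s^\#=R_{s'}$. The last expression in \eqref{R} also makes sense when $b_s=b_{s'}$.

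Let $A$ be a set of indices with $\Im b_s>0$. A \emph{contraction of $A$} is a continuous path $b(t)\in\C^r$, $0\le t\le1$, starting at $b$, with the following properties: $b_{s'}(t)=\overline{b_s(t)}$; the points $b_s(t)$ and $b_q(t)$ are distinct unless $q\in\{s,s'\}$; and $b_s(1)$ is real for $s\in A$. Along a contraction the operators $R_s(t)$ are continuous, and $R_s(1)=R_{s'}(1)=T_{ss'}$ for $s\in A$. For each $t$ they commute with each other, since this is an identity between rational functions of $b$.

\begin{proposition}\label{p1}
Suppose that along a contraction of $A$ we are given, for each $s\in A$,
\begin{itemize}
\item[(i)] operators $G_s(t)=\alpha_s(t)R_s(t)+\overline{\alpha_s(t)}R_{s'}(t)+\beta_s(t)$ on $M$, with $\alpha_s$ and $\beta_s$ continuous and $\beta_s$ real;
\item[(ii)] an open set $U_s\subset\C$ that contains the spectra of all $G_s(t)$, and a locally constant function $\epsilon_s:U_s\to\{1,-1\}$, both invariant under conjugation, such that $\epsilon_s(G_s(1))=P_s$.
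\end{itemize}
Then the $B_i(u)$ with real $u$ are self-adjoint for a nondegenerate Hermitian form on $M$ that has the same signature as the Hermitian operator $J\prod_{s\in A}P_s$. If $A$ contains all $s$ with $\Im b_s>0$, then $\Omega$ is reduced and all its points are real.
\end{proposition}

\begin{proof}
Put $E(t)=\prod_{s\in A}\epsilon_s(G_s(t))$, using the holomorphic functional calculus. The factors are commuting involutions, continuous in $t$. They are fixed by $\#$, because $G_s^\#=G_s$. Hence $JE(t)$ is Hermitian and invertible for every $t$, and its signature is that of $JE(1)=J\prod_{s\in A}P_s$.

Now $E(0)\in\B$. If $X\in\B$ and $X^\#=X$, then
$$JE(0)X=JXE(0)=X^*JE(0).$$
So $X$ is self-adjoint for the form $\langle JE(0)v,w\rangle$. Under the last assumption, $JE(1)$ is the identity and the form is positive definite. The generators of $\B$ are then simultaneously diagonalizable with real eigenvalues. It remains to apply Theorem B and Lemma \ref{l1}(a).
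\end{proof}

\section{An inequality for sums of transpositions}

In this section $\lambda$ is the rectangle, $N=n$, and all operators act on $S^\lambda$. We recall a theorem of Jucys and Murphy (see \cite{OV}). If $a\notin I$, every eigenvalue of $\sum_{j\in I}(a\,j)$ is the content (column minus row) of a box of $\lambda$. If $I$ consists of all indices other than $a$, this box is a removable corner. The contents of the rectangle lie in $[1-k,d-k]$, and its only removable corner has content $c$. Therefore
\begin{equation}\label{star}
\sum_{j\ne a}(a\,j)=c.
\end{equation}
For any signs $\sigma_j=\pm1$ we have $\sum_{j\ne a}\sigma_j(a\,j)=2\sum_{\sigma_j=1}(a\,j)-c$, and hence
\begin{equation}\label{signs}
\Big\|\sum_{j\ne a}\sigma_j(a\,j)\Big\|\le\mu.
\end{equation}

By convexity, \eqref{signs} holds for all coefficients in $[-1,1]$. We need the following improvement. Put $\delta(x)=\mu-\sqrt{\nu^2+x^2}$, so that $\delta\ge0$ on $[-1,1]$ and $\delta(\pm1)=0$.

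\begin{lemma}\label{l2}
If $x_j\in[-1,1]$, then $\displaystyle\Big\|\sum_{j\ne a}x_j(a\,j)\Big\|\le\mu-\sum_{j\ne a}\delta(x_j)$.
\end{lemma}

\begin{proof}
Let the $\sigma_j$ be independent random signs with means $x_j$. Since $(a\,j)^2=1$, it follows from \eqref{signs} that
$$\Big(\sum x_j(a\,j)\Big)^2+\sum(1-x_j^2)=\mathbb E\Big(\sum\sigma_j(a\,j)\Big)^2\le\mu^2$$
as Hermitian operators. So the norm is at most $\mu-\psi\big(\sum(1-x_j^2)\big)$, where $\psi(x)=\mu-\sqrt{\mu^2-x}$. The function $\psi$ is convex on $[0,\mu^2]$ and vanishes at $0$, so it is superadditive. Finally, $\psi(1-x^2)=\delta(x)$.
\end{proof}

\begin{proposition}\label{p2}
Let $a\ne a'$ and $P=(a\,a')$. For $j\ne a,a'$, let $\zeta_j$ be complex numbers such that $\kappa_j=2\zeta_j/(1+|\zeta_j|^2)$ satisfies $\Re\kappa_j>\cos\theta$. Put
$$G=c\cos\theta-\frac12\sum_{j\ne a,a'}\big(\zeta_j^{-1}(a\,j)+\zeta_j(a'\,j)\big).$$
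Then $\Re\langle Gv,Pv\rangle>0$ for all $v\ne0$. In particular, $G$ has no eigenvalue on the imaginary axis.
\end{proposition}

\begin{proof}
All sums in this proof are over $j\ne a,a'$. Let $\|v\|=1$ and $\gamma_j=\langle(a\,j)v,Pv\rangle$, so that $|\gamma_j|\le1$. Since $(a'\,j)=P(a\,j)P$, we have $\langle(a'\,j)v,Pv\rangle=\bar\gamma_j$. By \eqref{star}, $c\langle v,Pv\rangle=1+\sum\gamma_j$. Also $\frac12(\zeta_j^{-1}+\bar\zeta_j)=1/\kappa_j$. It follows that
\begin{equation}\label{GP}
\Re\langle Gv,Pv\rangle=\cos\theta-\frac1\nu\sum\Re(\eta_j\gamma_j),\qquad
\eta_j=\nu\Big(\frac1{\kappa_j}-\cos\theta\Big).
\end{equation}
Consider the circular segment
$$\Lambda=\{\eta:\ \Re\eta\ge0,\ |\eta-o|\le\mu/2\},\qquad o=1/\mu-\mu/2.$$
Its arc runs from $-i\cos\theta$ through $\sin\theta$ to $i\cos\theta$. The inequality $\Re\kappa_j>\cos\theta$ is equivalent to $|\eta_j-o|<\mu/2$. Together with $|\kappa_j|\le1$, it gives $\Re\eta_j>0$. So the numbers $\eta_j$ in \eqref{GP} are interior points of $\Lambda$.

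We claim that
\begin{equation}\label{claim}
\sum\Re(\eta_j\gamma_j)\le\mu-1/\mu=\nu\cos\theta\qquad\text{for arbitrary }\eta_j\in\Lambda.
\end{equation}
Put $g=\sin\theta+i\cos\theta$, and let $x_j,y_j\in[-1,1]$. Apply Lemma \ref{l2} to the operator $P+\sum x_j(a\,j)$, and pair its value at $v$ with the unit vector $\bar gPv$. This gives
$$\sin\theta+\sum x_j\Re(g\gamma_j)\le\mu-\sum\delta(x_j).$$
The same holds with $y_j$ and $\bar g$ in place of $x_j$ and $g$. Average the two inequalities and use $|\gamma_j|\le1$. We find that the inequality in \eqref{claim} holds whenever each $\eta_j$ belongs to one of the closed discs $D(x,y)$, $x,y\in[-1,1]$, with
$$\text{centre }\ \tfrac12(xg+y\bar g)\qquad\text{and radius }\ \tfrac12(\delta(x)+\delta(y)).$$

Since $g+\bar g=2/\mu$, the centre of $D(1,y)$ is $o+\frac12(\mu+(y-1)\bar g)$, and
$$|\mu+(y-1)\bar g|^2=\nu^2+y^2=(\mu-\delta(y))^2.$$
Thus $D(1,y)$ touches the circle $|\eta-o|=\mu/2$ from the inside. As $y$ increases from $-1$ to $1$, the point of contact moves continuously in the closed upper half-plane from $i\cos\theta$ to $\sin\theta$. So these discs cover the upper half of the arc of $\Lambda$, and the discs $D(x,1)$ cover the lower half. Now $\Lambda$ is the convex hull of its arc, and the left side of \eqref{claim} is real-linear in each $\eta_j$. This proves the claim.

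Interior points of $\Lambda$ stay in $\Lambda$ when multiplied by a number slightly larger than $1$. So the inequality \eqref{claim} is strict for them, and \eqref{GP} is positive. Finally, if $Gv=i\tau v$ with real $\tau$, then $\langle Gv,Pv\rangle$ is purely imaginary, so $v=0$.
\end{proof}

\section{Motion of the zeros and proof of Theorem \ref{t2}(a),(b)}

For $z\in\Hp$ put
$$\xi_z(w)=\frac{w-z}{w-\bar z},\qquad\kappa_z(w)=\frac{2\xi_z(w)}{1+|\xi_z(w)|^2}.$$
The map $\kappa_z$ identifies $\Hp\cup\bR$ with the closed unit disc; this is the Klein model centred at $z$. Geodesics become chords, $|\kappa_z(w)|=\tanh\dist(z,w)$, and $\kappa_z(\bar w)=\kappa_z(w)$. Therefore $\tanh\rho(z)$ is the Euclidean distance from $0$ to the Euclidean convex hull of the images of the remaining points. In particular it depends continuously on the configuration, and
\begin{equation}\label{tanh}
\cosh\rho(z)>\mu\iff\tanh\rho(z)>\cos\theta.
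\end{equation}
In the following lemma, points in the lower half-plane move by symmetry.

\begin{lemma}\label{l3}
{\rm(a)} Let $A$ be a set of points $z\in Z\cap\Hp$ with $\rho(z)>0$. These points can be moved continuously to $\bR$, where they stop, while the other points of $Z$ in $\Hp\cup\bR$ stay fixed. This can be done so that no moving point meets another point of $Z$ in $\Hp\cup\bR$, and so that for each $z\in A$ the number $\rho(z)$ is at least its initial value until $z$ reaches $\bR$.

{\rm(b)} If $0<\rho(Z)<\infty$, then $\rho(Z)$ can be increased by an arbitrarily small displacement of the non-real points.
\end{lemma}

\begin{proof}
We may assume that $A$ is nonempty. Work in the Klein model centred at a point of $A$, so that $0\in A$. For $p\in A$, let $K_p$ be the convex hull of the remaining points. Rotate the disc so that the point of $K_0$ nearest to $0$ is positive. Then $K_0$ lies in the half-plane $\Pi=\{\Re\kappa\ge\tanh\rho(0)\}$.

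In the first stage, $0$ stays fixed, and each $p\in A\setminus\{0\}$ moves by $p(t)=\min(t,1/|p|)\,p$, $t\ge1$. All points other than $0$ stay in $\Pi$, so $\rho(0)$ is at least its initial value. Let $p\in A\setminus\{0\}$ and $t|p|<1$. As $0\in K_p$, at time $t$ all points other than $p(t)=tp$ lie in $tK_p$. Moreover,
\begin{equation}\label{hilb}
\dist(tp,tq)>\dist(p,q)\qquad\text{for }t>1,\ q\ne p,\ t|q|<1.
\end{equation}
Indeed, the distance is half the logarithm of the cross-ratio of two points and the ends of their chord, and the left side is obtained from the right side by replacing the unit disc with a smaller concentric disc. Thus $\rho(p)$ is at least its initial value, and strictly larger for $t>1$ if that value is finite.

Two points can collide only if they lie on the same ray from $0$. If $q$ lies on the ray of $p\in A\setminus\{0\}$, then $|q|<|p|$, since $p\notin K_p$. Then $q\in[0,p]$, so either $q=0$ or $q\notin A$. Hence $q$ stays fixed, and $p$ moves away from it.

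When all these points have stopped, move $0$ along the real axis to $-1$. Its distance from $\Pi$ increases. This proves (a).

For (b), take $A=Z\cap\Hp$ and run the first stage for a short time. Then $\rho(p)$ exceeds the old value of $\rho(Z)$ for every $p\ne0$. Now move $0$ slightly towards $-1$. The same becomes true for this point, and it remains true for the others by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}{\rm(a),(b)}]
Suppose first that $\cosh\rho(Z)>\mu$, and apply Lemma \ref{l3}(a) with $A=Z\cap\Hp$. The motion visits only finitely many points of $\bR$, so we may choose the coordinate in such a way that $\infty$ is not among them and is not in $Z$. Consider any Schubert problem on $Z$. The partition $\lambda$ is the rectangle. The non-real points are simple, so the data are symmetric, and the motion is a contraction in the sense of Section 2.

Fix $s\in A$, and let $I_s=\{a\}$ and $I_{s'}=\{a'\}$. Then $P_s=T_{ss'}=(a\,a')$. For $j\ne a,a'$ put
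$$\xi_j(t)=\frac{z_j(t)-z_a(t)}{z_j(t)-z_{a'}(t)}.$$
These functions are continuous, finite and nonzero. They are all equal to $1$ when $z_a(t)$ is real. By Lemma \ref{l3} and \eqref{tanh}, the point nearest to $0$ in the convex hull of the numbers $2\xi_j/(1+|\xi_j|^2)$ has modulus greater than $\cos\theta$. This point depends continuously on $t$. Let $\omega(t)$ be its direction, $|\omega|=1$. Then the numbers $\zeta_j=\bar\omega\xi_j$ satisfy the hypothesis of Proposition \ref{p2}.

From \eqref{R} and \eqref{star} we get
$$\sum_{j\ne a,a'}\xi_j^{-1}(a\,j)=c-R_s,\qquad\sum_{j\ne a,a'}\xi_j(a'\,j)=c-R_{s'}.$$
So the operator $G$ of Proposition \ref{p2} preserves $M$, and there it equals
$$G_s(t)=\tfrac12(\omega R_s+\bar\omega R_{s'})+c(\cos\theta-\Re\omega).$$
Its spectrum lies in $U_s=\C\setminus i\R$. Put $\epsilon_s(x)=\operatorname{sign}\Re x$. At $t=1$ we have $\omega=1$ and $G_s(1)=P_s-c(1-\cos\theta)$. Since $|c|<\mu$ and $1-\cos\theta\le1/\mu^2$, it follows that $\epsilon_s(G_s(1))=P_s$. By Proposition \ref{p1}, $\Omega$ is reduced and consists of real points. This proves (b), and (a) in the case of strict inequality.

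The case $\cosh\rho(Z)=\mu$ follows by Lemma \ref{l3}(b) and Lemma \ref{l1}(b).
\end{proof}

\begin{remark}
Let $Z$ be any symmetric configuration of $n$ distinct points, and let $\ell$ be the number of points $z\in Z\cap\Hp$ with $\cosh\rho(z)\le\mu$. Take for $A$ the other points of $Z\cap\Hp$. The same argument produces a form whose signature is the value $\chi_\ell$ of the character of $S^\lambda$ on a product of $\ell$ disjoint transpositions. By Theorem B and \cite[Corollary 6.2]{MT}, at least $|\chi_\ell|$ solutions of $Z(V)=Z$, counted with multiplicity, are real. This is the bound of \cite{MT}, with the separated pairs counted as if they were real points.
\end{remark}

\section{A condition independent of the degree}

We prove the reality statement of Theorem \ref{t3}. Let $\Omega$ be the Schubert problem that contains $V$. By assumption $\lambda^s=(m_s)$ at each non-real point, so the data are symmetric. Let $A$ consist of all $s$ with $\Im b_s>0$, and put
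$$b_q(t)=\Re b_q+i(1-t)\Im b_q,\qquad
\varphi_s(t)=(m_s+1)\,\Im b_s(t)\sum_{q\ne s,s'}\frac{m_q}{|b_s(t)-b_q(t)|}.$$
Condition \eqref{sum} says that $\varphi_s(0)\le1$ for $s\in A$.

The vertical line through a conjugate pair contains no other point $b_q$. Otherwise the highest point $b_s$ on that line would satisfy $|b_s-b_q|<2\Im b_s$ for some $q\ne s,s'$, and $\varphi_s(0)$ would exceed $1$. Therefore $b(t)$ is a contraction, and every term of $\varphi_s(t)$ is strictly decreasing in $t$. By Lemma \ref{l1}(b), we may assume that $\varphi_s(t)<1$ for all $t\in[0,1]$.

Fix $s\in A$ and write $m=m_s$. For $j\notin I_s$, the operator $\sum_{i\in I_s}(i\,j)$ has the eigenvalues $m$ and $-1$ on $L_{(m)}\otimes\C^k$. Hence, for $q\ne s,s'$, the operators
$$\widetilde T_{sq}=T_{sq}-m_q(m-1)/2,\qquad\widetilde T_{s'q}=T_{s'q}-m_q(m-1)/2$$
have norm at most $m_q(m+1)/2$ on $M$. Omitting the argument $t$, put
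$$G_s=T_{ss'}+m+i\Im b_s\sum_{q\ne s,s'}\Big(\frac{\widetilde T_{sq}}{b_s-b_q}-\frac{\widetilde T_{s'q}}{\bar b_s-b_q}\Big).$$
By the symmetry of the configuration, $G_s$ differs from $\frac12(R_s+R_{s'})$ by a real scalar, and
$$\|G_s-(T_{ss'}+m)\|\le\varphi_s<1.$$

The module $L_{(m)}\otimes L_{(m)}$ is the direct sum of the $L_{(m+l,m-l)}$, $0\le l\le m$. On the $l$th summand $P_s$ acts as $(-1)^{m-l}$. The Hermitian operator $T_{ss'}$ acts there as the sum of the contents of $(m+l,m-l)$ minus twice that of $(m)$, which is $l(l+1)-m$. So the spectrum of $G_s$ lies in the union $U_s$ of the open discs of radius $1$ centred at the points $l(l+1)$. These discs are disjoint. Let $\epsilon_s=(-1)^{m-l}$ on the $l$th disc. Since $G_s(1)=T_{ss'}+m$, we have $\epsilon_s(G_s(1))=P_s$, and Proposition \ref{p1} shows that $V$ is real.\qed

\section{One conjugate pair and proof of Theorem \ref{t4}}

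A real change of variable multiplies all $\zeta_j$ by the same unimodular factor, so we may assume that $\infty\notin Z$. Then $\lambda$ is the rectangle. In this section $m=n-2\ge2$. We number the points so that $z_j=w_j$ for $j\le m$, and we write $a,a'$ for the indices of $z,\bar z$. Thus $J=(a\,a')$.

Let $\mathcal A$ be the commutative algebra generated by the $B_i(u)$ on the whole of $S^\lambda$. Let $\tau$ be the trace on $S^\lambda$ divided by the dimension, and put
$$Q(X,Y)=\tau(XY)-\tau(X)\tau(Y).$$
The space $S^\lambda$ is a direct sum of subspaces $M$, and all points of the corresponding $\Omega$ are real. By Lemma \ref{l1}(a), every joint eigenvalue of $\mathcal A$ takes conjugate values on $X$ and $X^\#$. Therefore $Q(X,Y^\#)$ is a positive semidefinite Hermitian form on $\mathcal A$, and
\begin{equation}\label{CS}
|Q(X,X)|\le Q(X,X^\#)\qquad\text{for }X\in\mathcal A.
\end{equation}

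We first compute $Q$ on linear combinations of transpositions. For $X=\sum_{i<j}x_{ij}(i\,j)$, with $x_{ji}=x_{ij}$, put $r_i(X)=\sum_{j\ne i}x_{ij}$ and $r(X)=\sum_ir_i(X)$.

\begin{lemma}\label{l4}
Up to a positive constant factor,
$$Q(X,Y)=\sum_{i<j}x_{ij}y_{ij}-\frac1m\sum_ir_i(X)r_i(Y)+\frac{r(X)r(Y)}{2m(m+1)}.$$
\end{lemma}

\begin{proof}
Both sides are $S_n$-invariant symmetric bilinear forms on the permutation module of unordered pairs. Both vanish when $X=\sum_{j\ne i}(i\,j)$ for some $i$: the left side by \eqref{star}, and the right side by substitution. The quotient by the span of these elements is the irreducible module of shape $(n-2,2)$, so the two forms are proportional. For $X=Y=(1\,2)$ the right side is $(m-1)/(m+1)>0$. The left side is positive too, because $(1\,2)$ is not a scalar on $S^\lambda$.
\end{proof}

We normalize $Q$ so that this factor is $1$. With indices running from $1$ to $m$, put
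$$X_1=\sum_j\zeta_j(a'\,j),\qquad X_2=\sum_{i<j}\zeta_i\zeta_j(i\,j)-\sum_j\zeta_j^2(a'\,j).$$
These operators belong to $\mathcal A$. To see this, put $\zeta_a=0$, so that $(\bar z-z)/(\bar z-z_j)=1-\zeta_j$ for all $j\ne a'$, and expand \eqref{B2} at $u=\bar z$. The residue and the constant term show that $\mathcal A$ contains
$$\sum_{j\ne a'}(1-\zeta_j)(a'\,j)\quad\text{and}\quad
\sum_{\substack{i<j\\ i,j\ne a'}}(1-\zeta_i)(1-\zeta_j)(i\,j)-\sum_{j\ne a'}(1-\zeta_j)^2(a'\,j).$$
By \eqref{star}, these equal $-X_1$ and $X_2+3X_1$ up to additive scalars. The operators $X_1^\#,X_2^\#$ are obtained by conjugating the coefficients and replacing $a'$ with $a$.

A common rotation of the $\zeta_j$ multiplies $X_1$ and $X_2$ by scalars, so we may assume that $p=\sum\zeta_j\ge0$. Put
$$y=\sum|\zeta_j-\zeta_*|^2=m-\frac{p^2}m,\qquad
\Sigma=\sum(\zeta_j-\zeta_*)^2,\qquad x=\frac{p^2}{m(m+1)}=\frac{m-y}{m+1}.$$
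For $j\le m$ we have $r_j(X_1)=\zeta_j$ and $r_j(X_2)=p\zeta_j-2\zeta_j^2$. Also $r_a(X_1)=r_a(X_2)=0$, $r_{a'}(X_1)=p$ and $r_{a'}(X_2)=-\sum\zeta_j^2$. Hence $r(X_1)=2p$, and
$$T:=r(X_2)=(m-3)(m-y)-3\Sigma.$$
Using $|\zeta_j|=1$, we obtain from Lemma \ref{l4}
\begin{align*}
Q(X_1,X_1^\#)&=2x-1=\frac{m-1-2y}{m+1},\\
Q(X_1,X_1)&=\frac{m-1}m\,(\Sigma+x),\\
Q(X_2,X_1^\#)&=\frac{p\,\big(T-(m-2)(m+1)\big)}{m(m+1)},\\
Q(X_2,X_2^\#)&=\binom m2-4-(m-4)(m-y)+\frac{|T|^2}{2m(m+1)}.
\end{align*}
The first line gives $y\le(m-1)/2$. The first two lines and \eqref{CS} give $|\Sigma+x|\le1$, and therefore $|\Sigma|\le2$.

The Gram determinant $Q(X_1,X_1^\#)Q(X_2,X_2^\#)-|Q(X_2,X_1^\#)|^2$ is nonnegative. Multiplying it by $2m(m+1)$ and completing the square in $T$, we get
$$|(m-1)(m-y)+3\Sigma|^2\le(m-1-2y)\big(m^2(m-1)-8y\big).$$
Since $\sqrt{1-2e}\le1-e-e^2/2$ for $0\le e\le1/2$, it follows that
$$(m-1)(m-y)-6\le m(m-1)\sqrt{1-\frac{2y}{m-1}}\le m(m-1)-my-\frac{y^2}2.$$
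Thus $y^2+2y\le12$, that is, $y\le\sqrt{13}-1$.

Suppose that $\rho(Z)=0$. Then $0$ lies in the convex hull of the $\zeta_j$. So the largest and the smallest of their arguments in $(-\pi,\pi]$ differ by at least $\pi$, and the sum of the two cosines is at most $0$. Hence $p\le m-2$ and $y\ge4-4/m$. For $m=2$ this contradicts $y\le(m-1)/2$. For $m\ge3$ it contradicts $y\le\sqrt{13}-1<8/3$.\qed

\section{Examples and proof of Theorem \ref{t1}}

All the statements about sharpness come from one family with four ramification points. Put $\varpi(e)=\prod_{j=2}^{k-1}|e-j|$. For $p\in\C\setminus\{0\}$, let $V_p\in\Gr$ be spanned by
$$\frac u{\varpi(1)}-\frac1{p\,\varpi(0)},\qquad u^2,\ \dots,\ u^{k-1},\qquad\frac{u^d}{\varpi(d)}-\frac{p\,u^{d-1}}{\varpi(d-1)}.$$
For $k=2$ the middle terms are absent and $\varpi=1$. The Wronskian of the monomials $u^e,u^2,\dots,u^{k-1},u^{e'}$, with $e\in\{0,1\}$ and $e'\in\{d-1,d\}$, is a fixed constant times $\varpi(e)\varpi(e')(e'-e)u^{e+e'-1}$. So the Wronskian of $V_p$ is proportional to
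$$u^{d-2}\Big(\mu u^2-\big((\mu-1)p+(\mu+1)p^{-1}\big)u+\mu\Big).$$
Given $\alpha\in(0,\pi/2]$, the zeros of the last factor are $e^{\pm i\alpha}$ precisely when
\begin{equation}\label{pp}
p=\frac{\mu\cos\alpha\pm\sqrt{1-\mu^2\sin^2\alpha}}{\mu-1}.
\end{equation}
In this case $Z=Z(V_p)$ consists of $e^{\pm i\alpha}$, the point $0$ with multiplicity $d-2\ge1$, and the point $\infty$ with multiplicity $(k-1)(d-k)\ge1$. The convex hull of $0$ and $\infty$ is the imaginary axis, so
$$\cosh\rho(Z)=1/\sin\alpha.$$

\begin{proof}[Proof of Theorem \ref{t2}{\rm(c)}]
The space $V_p$ contains only one linear polynomial up to a factor, so it determines $p$, and it is real only if $p$ is real. By \eqref{pp}, $p$ is not real when $1/\sin\alpha<\mu$. So every value of $\cosh\rho(Z)$ in $[1,d-1)$ occurs for a configuration that is not totally real.

All the $V_p$ lie in the same Schubert cells at $0$ and $\infty$. As $\alpha\to\theta$, the two solutions \eqref{pp} merge. By the implicit function theorem, the intersection at $\alpha=\theta$ is not transversal.
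\end{proof}

\begin{proof}[Proof of the Corollary]
Sufficiency follows from Theorem \ref{t2}(a). Suppose that $\cosh\dist(z,\conv F)<\mu$. Then there is a geodesic $\Gamma$ with ends in $F$ such that $\cosh\dist(z,\Gamma)<\mu$. Indeed, if $z\notin\conv F$, the nearest point of $\conv F$ lies on such a geodesic. Otherwise $z$ lies on such a geodesic or in an ideal triangle with vertices in $F$. In the latter case it is within distance $\frac12\log3$ of a side, and $\cosh(\frac12\log3)<2\le\mu$.

Choose the coordinate so that $\Gamma$ is the imaginary axis and $z=e^{i\alpha}$ with $0<\alpha\le\pi/2$. Then the space $V_p$ given by \eqref{pp} is not real.
\end{proof}

\begin{proof}[Sharpness in Theorem \ref{t3}]
Take $k=2$ and $d=m+2$, so that $\mu=m+1$. Let $\sin\alpha>1/\mu$, and let $p\notin\R$ be given by \eqref{pp}. The antilinear involution $h(u)\mapsto u^d\,\overline{h(1/\bar u)}$ sends $u-1/p$ to a multiple of $u^{d-1}(u-\bar p)$, which does not belong to $V_p$. So $V_p$ is not real with respect to the unit circle.

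Now substitute $u=e^{-i\alpha}(x-i)/(x+i)$. We obtain a non-real space of polynomials in $x$ without common zeros. The zeros of its Wronskian are $\pm i$, each of multiplicity $m$, the point $\infty$, and one real point $w$ with $|w-i|=1/\sin\alpha$. The left side of \eqref{sum} equals $\sin\alpha$, which can be arbitrarily close to $1/(m+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Write $f=f_1/f_0$ with coprime polynomials, and let $V$ be their span. Then $V\in\Gr$ with $k=2$, and $Z(V)$ is the configuration of the $2d-2$ critical points of $f$. A change of basis in $V$ replaces $f$ by an equivalent function, so $f$ is equivalent to a real function if and only if $V$ is real. The first assertion now follows from Theorem \ref{t2}(a).

For the second, take $p$ from \eqref{pp} with $\sin\alpha>1/(d-1)$. As $p$ is not real, $p\ne1/p$, and the function
$$f(u)=u^{d-1}\,\frac{u-p}{u-1/p}$$
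has degree $d$. It corresponds to the non-real space $V_p$. Its critical points form a symmetric configuration with $\cosh\rho(Z)=1/\sin\alpha$, and this number can be arbitrarily close to $d-1$.
\end{proof}

\end{document}
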